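\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^{d-1}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\bD}{\mathbf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Beyond wave breaking in several dimensions]{Dissipative solutions beyond wave breaking for the nonlinear variational wave equation in several space dimensions}
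\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We continue solutions of the nonlinear variational wave equation $u_{tt}-c(u)\dv(c(u)\nabla u)=0$ past the formation of singularities in every dimension $d\ge2$. The initial data are smooth and range over a Sobolev neighborhood of a plane wave, of any amplitude, whose first singularity is nondegenerate. No symmetry or analyticity is assumed, and $c$ need not be monotone. The singularity starts on a set of codimension two, from which two characteristic hypersurfaces issue. The solution is $C^1$ across one of them. Across the other it has a profile of order $|x|^{2/3}$ and loses energy at a rate which we compute. The solution is unique among those with the same leading behavior, and it depends continuously on the data.
\end{abstract}

\maketitle

\section{Introduction}

We study the nonlinear variational wave equation (NVW) in $d\ge2$ space dimensions,
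\begin{equation}\label{nvw}
u_{tt}-c(u)\dv\big(c(u)\nabla u\big)=0,\qquad u|_{t=0}=u_0,\quad u_t|_{t=0}=u_1 .
\end{equation}
The space variable is $(x,y)\in\R\times\T$, and $c$ is a smooth function with $\kappa^{-1}\le c\le\kappa$. This is the Euler--Lagrange equation of the action $\iint(u_t^2-c^2|\nabla u|^2)$, and its smooth solutions conserve the energy
\[
\cE(t)=\frac12\int\big(u_t^2+c(u)^2|\nabla u|^2\big)\,dx\,dy .
\]
The gradient of a smooth solution can become infinite in finite time while $u$ stays bounded \cite{GHZ}. This is called wave breaking, and the basic problem is to say what happens afterwards.

On the line there is a detailed answer. Bressan and Zheng \cite{BZ} constructed global conservative solutions. Holden and Raynaud \cite{HR} showed that these form a semigroup once the energy measures are included among the unknowns. Their uniqueness, Lipschitz stability and generic regularity are proved in \cite{BCZ,BC2,BC1}. Dissipative solutions were constructed for monotone $c$ by Zhang and Zheng \cite{ZZ} and by Bressan and Huang \cite{BH}. Bressan, Huang and Yu \cite{BHY} described both kinds of solution near a generic breaking point.

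All this work uses the two families of characteristic curves, which have no counterpart when $d\ge2$. In that case blow-up is known for radial solutions \cite{HW}. We are not aware of a published result that continues an open set of smooth solutions of \eqref{nvw} beyond wave breaking. The corresponding question in gas dynamics is the shock development problem, see \cite{Ch2,SV}. Here we solve the problem for the NVW equation near plane waves, in the dissipative class.

We now describe the construction. We label a family of characteristic hypersurfaces by a variable $X$, and we regard $x$ and $U=u$ as functions of $(t,X,y)$. With $x_X=\psi^2$ and $U_X=\psi\chi$, the equation becomes a system for $Z=(x,U,\psi,\chi)$ whose coefficients remain smooth when $u_x=\chi/\psi$ blows up. This extends the change of variables of \cite{BZ,HR}, but the system is no longer semilinear, and it degenerates where $\psi=0$. The picture to keep in mind is $\psi=X^2-t$. The set $\psi=\psi_X=0$ is the \emph{crease}. The branch $X>0$ of $\psi=0$ is the \emph{front}. The characteristic hypersurface of the opposite family through the crease is the \emph{horizon}.

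In Section \ref{sec:ahead} we prove that $Z$ is smooth up to the front and the horizon. The derivatives of highest order are estimated with a weight which vanishes there. The point is that its order of vanishing can be chosen independently of the number of derivatives.

In physical space a wedge remains between the horizon and the front, and we fill it in Section \ref{sec:behind}. Dissipation means that characteristics which reach the front end there. The position of the front and the value of $u$ on it are therefore determined by the solution ahead, and we are left with a degenerate Dirichlet problem in a known domain. In logarithmic coordinates centered at the crease, its leading part is
\[
\partial_\tau^2-\partial_r^2+\frac{2}{\sinh^2r},\qquad r>0 .
\]
The potential is positive. This gives an energy estimate sharp enough to correct an approximate solution which is accurate only to leading order.

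The outcome is the following result, stated in full as Theorem \ref{th:main}.

\medskip\noindent\textbf{Theorem.} \emph{Let $d\ge2$, and consider a plane wave which breaks at time $\bar T$ in a nondegenerate way. There is $T>\bar T$ such that the following holds for all smooth perturbations of its data which are supported in a given compact set and are small in a Sobolev norm of finite order. The classical solution breaks before time $T$, and it extends to a weak solution with $(u_t,\nabla u)\in C([0,T];L^2)$. The gradient is unbounded exactly along a characteristic hypersurface $x=\phi(t,y)$, $t\ge T_*(y)$, and
\[
\cE(0)-\cE(t)\simeq\int_{\T}\big(t-T_*(y)\big)_+^{1/2}\,dy .
\]
The solution is unique among those with the same leading behavior in the wedge, and it depends continuously on the data.}
\medskip

Here and below $f\simeq h$ means that $f$ lies between two positive constant multiples of $h$. The theorem is local in time after breaking. We do not prove uniqueness among all weak solutions, and we make no claim about conservative continuations.

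Several ideas come from the theory of shocks. Coordinates built on an eikonal function, and degenerate top order estimates from which regular ones are recovered at lower order, are central to Christodoulou's work \cite{Ch1}; see \cite{SHLW} for nearly planar waves. The crease, the singular boundary and the horizon were constructed for the Euler equations by Abbrescia and Speck \cite{AS1,AS2} and by Shkoller and Vicol \cite{SV}. In that setting $x_X$ vanishes to first order, while here it vanishes to second order. The unknowns \eqref{good} are a form of Alinhac's good unknown \cite{Al}. A top order loss independent of the number of derivatives is also exploited in \cite{RS}. The configuration we construct is modeled on the one-dimensional dissipative solution of \cite[Section 4]{BHY}.

\subsection{Physical background}
In the inertial model of a nematic liquid crystal \cite{Sa,HS}, $u$ is the angle of a planar director field, and $c^2$ is a combination of $\cos^2u$ and $\sin^2u$ with positive coefficients. Equation \eqref{nvw} is the isotropic extension of that model to several dimensions. This wave speed is not monotone. Our result applies to it, and to every other nonconstant $c$; see Section \ref{sec:ex}.

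\section{An equivalent system}\label{sec:sys}

The indices $a,b$ run over $t,y_1,\dots,y_{d-1}$, with $0$ standing for $t$, and $g^{ab}=\operatorname{diag}(1,-c^2,\dots,-c^2)$. Let $\cN[u]$ be the left-hand side of the equation in \eqref{nvw}, and let $\cN'$ be the same operator in the variables $(t,y)$ alone.

Consider any change of variables $x=x(t,X,y)$ with $x_X>0$. Put $U(t,X,y)=u(t,x,y)$ and
\begin{gather*}
\mu=x_X,\qquad \rho=U_X/x_X,\qquad \ell^a=g^{ab}x_b,\qquad \ell=\ell^a\partial_a,\\
n=c^2(1+|\nabla_yx|^2)-x_t^2,\qquad \gamma=cc'(1+|\nabla_yx|^2).
\end{gather*}
Then $u_x=\rho$ and $u_a=U_a-x_a\rho$. The space-time divergence of a vector field $A$ is given by
\begin{equation}\label{piola}
\mu\,(\text{divergence of }A)=\partial_a(\mu A^a)+\partial_X(A^x-x_aA^a).
\end{equation}
Now $\cN[u]$ is the divergence of $A=(u_t,-c^2\nabla u)$ plus $cc'|\nabla u|^2$. For this field
\begin{equation}\label{flux}
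\mu A^a=\mu g^{ab}U_b-\ell^aU_X,\qquad A^x-x_aA^a=-\ell U-n\rho .
\end{equation}
Since $\partial_X(\ell U)=\ell U_X+g^{ab}\mu_aU_b-2cc'U_X\nabla_yx\cdot\nabla_yU$, we obtain
\begin{equation}\label{star}
\mu\cN[u]=\mu\cN'[U]-2\ell U_X-(\partial_a\ell^a)U_X+\gamma\rho U_X-\partial_X(n\rho).
\end{equation}
The form $f_th_t-c^2\nabla f\cdot\nabla h$, multiplied by $\mu$ and written in the new variables, is
\begin{equation}\label{Gamma}
\Gamma(f,h)=\mu g^{ab}f_ah_b-(\ell f)h_X-(\ell h)f_X-\frac n\mu f_Xh_X .
\end{equation}
Thus the level sets of $X$ are characteristic exactly when $n=0$. We also note that
\begin{equation}\label{dn}
n_a=2\gamma U_a-2\ell x_a,\qquad n_X=2\gamma U_X-2\ell\mu .
\end{equation}
Write $x_X=\psi^2$, $U_X=\psi\chi$ and $e=\gamma\chi-2\ell\psi$. Then $n_X=2\psi e$, and \eqref{star} reads
\begin{equation}\label{star2}
\mu\cN[u]=\psi\big(\psi\cN'[U]-2\ell\chi-(\partial_a\ell^a)\chi\big)+\chi e-\partial_X(n\chi/\psi).
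\end{equation}
We arrive at the following system for $Z=(x,U,\psi,\chi)$:
\begin{equation}\label{sys}
\begin{gathered}
x_t=c(U)\sqrt{1+|\nabla_yx|^2},\qquad x_X=\psi^2,\qquad U_X=\psi\chi,\\
2\ell\psi=\gamma\chi,\qquad 2\ell\chi+(\partial_a\ell^a)\chi=\psi\cN'[U].
\end{gathered}
\end{equation}
Where $\psi>0$, it is equivalent to the NVW equation together with the eikonal equation for $X$. At $t=0$ we take $x=X$ and $\psi=1$. The data $(u_0,u_1)$ then determine all derivatives of $Z$ at $t=0$.

We shall use the usual energy current, written in the new variables. For a scalar $R$ and a covector with components $V_a$, put $V^a=g^{ab}V_b$ and
\begin{align*}
\cJ^a&=(\psi V_0-x_tR)(\psi V^a-\ell^aR)-\tfrac12\delta^a_0\big(\psi^2V^bV_b-2\psi R\,\ell^bV_b\big),\\
\cJ^X&=-V_0\,\ell^bV_b+\tfrac12x_tV^bV_b,\qquad\qquad \cJ(df)=\cJ^af_a+\cJ^Xf_X .
\end{align*}
For a solution of \eqref{sys}, we call $df$ \emph{future causal} if $\Gamma(f,f)\ge0$ and $\ell f>0$.

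\begin{lemma}\label{lem:current}
Let $Z$ solve \eqref{sys}, with $\psi>0$. The following statements hold with constants depending only on bounds for $U,\psi$ and the first two derivatives of $Z$.
\begin{enumerate}
\item[(i)] $\cJ^0\simeq R^2+\psi^2|V|^2$, $|\cJ^a|\le C\cJ^0$ and $-\cJ^X\simeq|V|^2$. Moreover, $\cJ(df)\ge0$ if $df$ is future causal.
\item[(ii)] Let
\[
\mathsf F=2\ell R-\psi g^{ab}\partial_aV_b,\qquad \mathsf G_a=\partial_XV_a-\psi\partial_aR,\qquad \mathsf H_{ab}=\partial_aV_b-\partial_bV_a .
\]
Then
\[
|\partial_a\cJ^a+\partial_X\cJ^X|\le C\big((|R|+\psi|V|)(|\mathsf F|+\psi|\mathsf H|)+|V||\mathsf G|+R^2+|V|^2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the covector in physical space with $\Pi_x=R/\psi$ and $\Pi_a=V_a-x_aR/\psi$, and let $\Pi'$ be its spatial part. Then $\cJ$ is the transform, as in \eqref{piola}, of the causal vector field $\big(\frac12(\Pi_0^2+c^2|\Pi'|^2),-c^2\Pi_0\Pi'\big)$. This gives (i), except for the bound on $\cJ^X$, which follows from $x_t>c|\nabla_yx|$. For (ii) we expand the divergence and substitute $\partial_XV_a=\psi\partial_aR+\mathsf G_a$. Apart from terms in which a coefficient is differentiated, the result is
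\[
-(\psi V_0-x_tR)\mathsf F+(x_tV^a-V_0\ell^a)\mathsf G_a-(\ell^aV_a)\mathsf G_0+\psi(\psi V^a-\ell^aR)\mathsf H_{a0}.\qedhere
\]
\end{proof}

\section{The initial data and the domain of existence}\label{sec:data}

\begin{definition}\label{def:plane}
Let $\bar u_0,\bar u_1$ be smooth functions of $x$ such that $\bar u_0'$ and $\bar u_1$ have compact support. They generate a \emph{nondegenerate plane wave} with breaking time $\bar T>0$ if the following holds. For some $T_0>\bar T$, the system \eqref{sys} has a smooth solution $\bar Z(t,X)$ on $[0,T_0]\times\R$ with these data. For $t\le\bar T$ we have $\bar\psi>0$ except at one point, which after a translation is $(\bar T,0)$. At that point
\[
\bar\psi=0,\qquad \bar\psi_t<0,\qquad \bar\psi_{XX}>0 .
\]
\end{definition}

We fix such a wave and a number $L>0$.

\begin{definition}
The set $\cD=\cD(N_0,\varepsilon)$ consists of the smooth pairs $(u_0,u_1)$ on $\R\times\T$ which equal $(\bar u_0,\bar u_1)$ for $|x|\ge L$ and satisfy $\|(u_0-\bar u_0,u_1-\bar u_1)\|_{H^{N_0}}<\varepsilon$.
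\end{definition}

The domain on which we solve \eqref{sys} depends on the solution. To describe it, let $m\ge5$ be an integer and let $\varepsilon_1>0$ be small. A \emph{state} is a smooth function $Z$ on $[0,T_0]\times\R\times\T$ which equals $\bar Z$ for $|X|\ge L+2\kappa T_0+1$ and satisfies $\|Z-\bar Z\|_{C^m}\le\varepsilon_1$. A state need not solve \eqref{sys}. Positive constants denoted $c_0,C_0$ depend only on $\bar Z$ and $c$.

Near $(t,X)=(\bar T,0)$, the set $\cM=\{\psi_X=0\}$ is a hypersurface transversal to $\partial_X$. Where $\psi_X\ge0$ we put $w=\psi$. Where $\psi_X\le0$ we let $w$ be the solution of
\begin{equation}\label{HJ}
\psi^2g^{ab}w_aw_b=2(\ell w)w_X,\qquad w=\psi\ \text{ on }\cM,
\end{equation}
for which $dw$ is close to $d\psi$. This Cauchy problem is noncharacteristic, because the characteristics have direction $-\partial_X+O(\psi^2)$. Along them $w$ is constant and $t$ is nondecreasing. Let $\alpha_0=-\bar\psi_t(\bar T,0)$ and
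\[
Q=\{\bar T-\delta_0^2\le t\le T_1,\ |X|\le\delta_0\},\qquad \bar T<T_1\le\bar T+\delta_0^2 .
\]
If $\delta_0$ and then $\varepsilon_1$ are small, we have $\psi_{XX}\ge c_0$ on $Q$, and both $d\psi$ and $dw$ are as close as we wish to $-\alpha_0\,dt$. By \eqref{HJ},
\begin{equation}\label{wX}
w_X=-(1+o(1))\frac{\alpha_0}{2c}\,\psi^2\qquad\text{where }\psi_X<0 .
\end{equation}
So $w$ decreases in $X$ to the left of $\cM$ and increases to the right. For $Z=\bar Z$ and $t\le\bar T$, it follows that $w>0$ on the bottom and the sides of $Q$.

We choose $T_1$ close to $\bar T$, and then $\varepsilon_1$ and $\delta_1$ small, so that every state has two further properties. First, $w\ge c_0>\delta_1T_1$ on the bottom and the sides of $Q$. Second, $\psi\ge c_0$ outside $Q$ for $t\le T_1$. These choices do not depend on $m$. Put
\[
\hat w=\min\{w,\delta_1(T_1-t)\}\ \text{ in }Q,\qquad \hat w=\delta_1(T_1-t)\ \text{ outside }Q,
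\]
and
\[
\Omega_z=\Omega_z[Z]=\{0\le t\le T_1,\ \hat w\ge z\},\qquad 0\le z\le z_0=\delta_1(T_1-\bar T/2).
\]
Then $\Omega_{z_0}$ is the slab $0\le t\le\bar T/2$. We have $\hat w_t\le-c_0$ and $\ell\hat w\le-c_0$. In particular, the sets $\Omega_z$ are subgraphs $\{0\le t\le t_z(X,y)\}$ of uniformly Lipschitz functions.

\begin{lemma}\label{lem:geom}
Let $Z$ be a state.
\begin{enumerate}
\item[(i)] We have $w\le\frac32\psi$ on $\Omega_0\cap Q$.
\item[(ii)] If a state $Z'$ equals $Z$ on $\Omega_z[Z]$, then $\Omega_z[Z']=\Omega_z[Z]$.
\item[(iii)] If $Z$ solves \eqref{sys} on $\Omega_z$, then $-d\hat w$ is future causal there, and the map $(t,X,y)\mapsto(t,x,y)$ is injective on $\Omega_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Follow a characteristic of \eqref{HJ} from $\cM$, with parameter $-X$. Initially $\psi=w$, and the derivative of $\psi$ is $-\psi_X+O(\psi^2)\ge-C_0\psi^2$. The parameter interval has length at most $2\delta_0$, which gives the claim.

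(ii) The characteristic joining a point of $\Omega_z$ back to $\cM$ stays in $\Omega_z$. Hence the two functions $\hat w$ agree on $\Omega_z[Z]$. Both are strictly decreasing in $t$.

(iii) By \eqref{Gamma}, $\Gamma(w,w)=0$ where $\psi_X<0$, and $\Gamma(\psi,\psi)\ge0$ where $\psi_X\ge0$. This gives the first claim. For fixed $(t,y)$, the set $\{w<z\}$ is empty or an interval $(X_1,X_2)$, and $x$ is strictly increasing in $X$ on either side of it. As $t$ grows, the interval opens from a point of $\cM$. We have $\frac d{dt}x(t,X_i,y)=x_t-\psi^2w_t/w_X$. This is at least $x_t>0$ for $i=2$, and by \eqref{wX} it is close to $-c$ for $i=1$. Hence $x(t,X_1,y)<x(t,X_2,y)$.
\end{proof}

\section{Existence up to the front and the horizon}\label{sec:ahead}

\subsection{A priori estimates}
Let $I_N$ be the $L^2$ norm, at $t=0$, of the derivatives of $Z-\bar Z$ of order at most $N+1$.

\begin{lemma}\label{lem:apriori}
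There is an even integer $K$, depending only on $\bar Z$ and $c$, with the following property. Let $N\ge2K$ be even, let $0<z\le z_0$, and let $Z$ be a state which solves \eqref{sys} on $\Omega_z$. Then
\[
\|Z-\bar Z\|_{H^{N-2K}(\Omega_z)}\le CI_N .
\]
The constant $C$ depends on $N$ and on $\|Z-\bar Z\|_{C^{N/2+2}(\Omega_z)}$, but not on $z$.
\end{lemma}

\begin{proof}
The constants $C$, and those implied by $O(\cdot)$, may depend on the quantities named in the lemma. The constants $c_0,C_0$ depend neither on these nor on $K$.

\textbf{Step 1.} We differentiate the system. Let $P_a=x_a$ and $W_a=U_a$. Let $\Phi$ be the vector of all derivatives in $(t,X,y)$, of order at most $N$, of the differences between $U,P,W,\psi,\chi$ and their planar counterparts. Let $\Phi'$ be obtained from $\Phi$ by omitting the derivatives of $W-\bar W$ and $\chi-\bar\chi$ of order exactly $N$.

For $|\alpha|=N$ write $\dot\psi=\partial^\alpha(\psi-\bar\psi)$, and similarly for the other unknowns. We apply $\partial^\alpha$ to \eqref{sys}, to $\ell P_a=\gamma W_a$, which follows from \eqref{dn}, and to $\partial_XP_a=\partial_a(\psi^2)$ and $\partial_XW_a=\partial_a(\psi\chi)$. Then we subtract the same equations for $\bar Z$. In each product at most one factor carries more than $N/2+1$ derivatives. Therefore
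\begin{equation}\label{diff}
\begin{gathered}
2\ell\dot\psi=\gamma\dot\chi+O(|\Phi'|),\qquad \ell\dot P_a=\gamma\dot W_a+O(|\Phi'|),\\
\partial_X\dot P_a=2\psi\,\partial_a\dot\psi+O(|\Phi'|),\qquad
\partial_X\dot W_a=\psi\,\partial_a\dot\chi+\chi\,\partial_a\dot\psi+O(|\Phi|),\\
2\ell\dot\chi+\chi g^{ab}\partial_a\dot P_b-\psi g^{ab}\partial_a\dot W_b=O(|\Phi|).
\end{gathered}
\end{equation}
The first three errors involve only $\Phi'$ because $\ell^a$ and $\gamma$ depend only on $U$ and $P$. The first line and the identity $U_a=W_a$ also give $|\ell\Phi'|\le C|\Phi|$.

\textbf{Step 2.} We remove the derivatives of $\dot P$ and $\dot\psi$ by introducing
\begin{equation}\label{good}
R=\dot\chi-\rho\dot\psi,\qquad V_a=\dot W_a-\rho\dot P_a,\qquad \rho=\chi/\psi .
\end{equation}
Let $\Lambda=1+|\psi_X|/\psi$. Then $|\rho|\le C_0/\psi$, $|\partial_a\rho|\le C_0/\psi^2$ and $|\rho_X|\le C_0\Lambda/\psi$. In the notation of Lemma \ref{lem:current}, the equations \eqref{diff} give
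\begin{gather*}
\mathsf F=-\gamma\rho\dot\chi-2(\ell\rho)\dot\psi+O(|\Phi|+|\Phi'|/\psi),\\
\mathsf G_a=-\rho_X\dot P_a+O(|\Phi|+|\Phi'|/\psi),\qquad \psi\mathsf H_{ab}=O(|\Phi'|/\psi).
\end{gather*}
From now on, quadratic expressions in $R,V,\dot\psi,\dot P$ are summed over $|\alpha|=N$. Since $|\Phi|^2\le C(R^2+|V|^2+|\Phi'|^2/\psi^2)$, we obtain
\begin{equation}\label{divJ}
|\partial_a\cJ^a+\partial_X\cJ^X|\le C_0\Big(\frac{R^2}\psi+\frac{\dot\psi^2}{\psi^3}+\Lambda|V|^2+\Lambda\frac{|\dot P|^2}{\psi^2}\Big)+C\Big(R^2+|V|^2+\frac{|\Phi'|^2}{\psi^2}\Big).
\end{equation}
The first constant is independent of $N$, because the terms which produce it do not mix different $\alpha$.

\textbf{Step 3.} We choose the weight. Fix $\delta_2>0$ smaller than the values of $w^3/\psi$ on the bottom and the sides of $Q$. Put
\[
\Theta=\min\{w^3/\psi,\delta_2\}^K\,e^{\lambda(X-t)},
\]
where the minimum means $\delta_2$ outside $Q$. We claim that for $\lambda\ge\lambda_0(K)$,
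\begin{equation}\label{coerc}
\begin{gathered}
\cJ(-d\log\Theta)\ge c_0\big((K/\psi+\lambda)R^2+(K\Lambda+\lambda)|V|^2\big),\\
-\ell\log\Theta\ge c_0(K/\psi+\lambda).
\end{gathered}
\end{equation}
The exponential contributes $\lambda(\cJ^0-\cJ^X)\simeq\lambda(R^2+|V|^2)$ to the first expression and $\lambda x_t$ to the second. This suffices where the minimum is $\delta_2$, since $\psi\ge c_0$ there by Lemma \ref{lem:geom}(i). Elsewhere we write
\[
-d\log\frac{w^3}\psi=\Big(\frac3w-\frac2\psi\Big)(-dw)+\frac{d\psi-2dw}\psi .
\]
The first term is a nonnegative multiple of a future causal covector. The covector $d\psi-2dw$ is close to $\alpha_0\,dt$, and its $X$-component is $-|\psi_X|+O(\psi^2)$ on both sides of $\cM$. By Lemma \ref{lem:current}(i),
\[
\cJ(d\psi-2dw)\ge c_0(R^2+|\psi_X||V|^2)-C_0\psi^2|V|^2,\qquad \ell\psi-2\ell w\ge c_0 .
\]
This proves \eqref{coerc}.

Write $\av f=\int_{\Omega_z}\Theta f$. Let $I$ denote multiples of $I_N^2$; these are the only terms whose constants may depend on $\lambda$. We integrate the divergence of $\Theta\cJ$ over $\Omega_z$. The flux through the upper boundary is nonnegative by Lemmas \ref{lem:current}(i) and \ref{lem:geom}(iii). Hence
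\begin{equation}\label{energy}
\av{(K/\psi+\lambda)R^2+(K\Lambda+\lambda)|V|^2}\le I+C_0\av{|\partial_a\cJ^a+\partial_X\cJ^X|}.
\end{equation}

\textbf{Step 4.} We estimate the transported quantities. Let $q$ be one of $\psi^{-2}$, $\Lambda/\psi$, $1/\psi$. In each case $|\ell q|\le C_0q/\psi$. Let $h$ be a part of the vector $\Phi'$, and integrate the divergence of $\Theta q|h|^2\ell$. For $K$ large in terms of $c_0,C_0$, the second inequality in \eqref{coerc} and the Cauchy--Schwarz inequality give
\begin{equation}\label{hardy}
\av{q(K/\psi+\lambda)|h|^2}\le I+\frac{C_0}K\av{q\psi|\ell h|^2}.
\end{equation}
By \eqref{diff} and \eqref{good}, for each $\alpha$,
\[
|\ell\dot\psi|\le C_0(|R|+|\dot\psi|/\psi)+C|\Phi'|,\qquad |\ell\dot P|\le C_0(|V|+|\dot P|/\psi)+C|\Phi'| .
\]
We use \eqref{hardy} for $\dot\psi$ with $q=\psi^{-2}$ and for $\dot P$ with $q=\Lambda/\psi$. Then we use it for both with $q=1/\psi$. For $K$ large this yields
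\begin{align}
\av{\dot\psi^2/\psi^3+\Lambda|\dot P|^2/\psi^2}&\le I+\av{R^2/\psi+\Lambda|V|^2}+C\av{|\Phi'|^2/\psi^2},\label{tr1}\\
\av{(\dot\psi^2+|\dot P|^2)/\psi^2}&\le I+\av{R^2+|V|^2}+C\av{|\Phi'|^2}.\notag
\end{align}
The second inequality implies $\av{|\Phi|^2}\le I+C\av{R^2+|V|^2+|\Phi'|^2}$. Finally we use \eqref{hardy} with $h=\Phi'$ and $q=1/\psi$. For $\lambda$ large, the term $C\av{|\Phi'|^2}$ is absorbed, and
\begin{equation}\label{tr2}
\av{|\Phi|^2+|\Phi'|^2/\psi^2}\le I+C\av{R^2+|V|^2}.
\end{equation}

\textbf{Step 5.} Insert \eqref{divJ}, \eqref{tr1} and \eqref{tr2} in \eqref{energy}. We fix $K$ large in terms of $c_0,C_0$, and then $\lambda$ large in terms of $K$ and $C$. Everything on the right except $I$ is absorbed. Thus $\av{|\Phi|^2}\le I$.

On the support of $\Phi$, the weight $\Theta$ is bounded below by a multiple of $\hat w^{3K}$, and hence of $(t_z-t)^{3K}$. For $j\ge2$, Hardy's inequality gives
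\[
\int_0^{t_z}(t_z-t)^{j-2}h^2\,dt\le C\Big(h(0)^2+\int_0^{t_z}(t_z-t)^jh_t^2\,dt\Big).
\]
Applied $3K/2$ times, it removes the weight at the cost of $3K/2$ derivatives. The function $x-\bar x$ is recovered by integrating $P_0-\bar P_0$ in time.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{th:ahead}
Let $m\ge2K+d+6$. There are $N_0$ and $\varepsilon$ such that, for all data in $\cD(N_0,\varepsilon)$, some state $Z$ solves \eqref{sys} on $\Omega_0[Z]$ with these data. It satisfies $\|Z-\bar Z\|_{C^m}\le C\varepsilon$. The set $\Omega_0$ and the restriction of $Z$ to it are uniquely determined.
\end{theorem}

\begin{proof}
Call $z$ \emph{attained} if some state solves the Cauchy problem on its own set $\Omega_z$. The value $z_0$ is attained for small $\varepsilon$, by the stability of classical solutions on $[0,\bar T/2]$.

Let $z>0$ be attained by $Z$. Lemma \ref{lem:apriori} with $N=2m-4$ gives $\|Z-\bar Z\|_{H^{m+d+2}(\Omega_z)}\le C\varepsilon$, provided $N_0$ is large. This bounds the $C^{m+1}$ norm. By induction on $N$, all higher norms on $\Omega_z$ are bounded independently of $z$. We now replace $Z-\bar Z$ by its Stein extension from $\Omega_z$, cut off for large $|X|$. The extension operator is bounded on every Sobolev space, uniformly over uniformly Lipschitz domains \cite[Chapter VI]{St}. By Lemma \ref{lem:geom}(ii), the set $\Omega_z$ does not change. We may therefore assume that
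\[
\|Z-\bar Z\|_{C^m}\le C\varepsilon\le\varepsilon_1/2,
\]
and that all higher norms are bounded independently of $z$. By the Arzel\`a--Ascoli theorem, the infimum of the attained values is attained.

It remains to show that an attained value $z>0$ can be lowered. By Lemma \ref{lem:geom}, $Z$ defines a smooth solution $u$ on the image $\Omega'$ of $\Omega_z$ in physical space, and the upper boundary of $\Omega'$ is nowhere timelike. Extend $u$ to a smooth function $u'$ on $0\le t\le T_1$, locally constant for large $|x|$. The function $\cN[u']$ vanishes to infinite order on $\Omega'$. So there are cutoffs $\zeta_j$, equal to one near $\Omega'$, with $\zeta_j\cN[u']\to0$ in $C^\infty$.

Classical solutions are stable under perturbation of the source. Hence for large $j$ the equation $\cN[u_j]=(1-\zeta_j)\cN[u']$ has a smooth solution on $0\le t\le T_1$ with the given data. It equals $u$ on $\Omega'$ by finite speed of propagation, and it solves \eqref{nvw} near $\Omega'$. The rays which generate the level sets of $X$ leave $\Omega'$ transversally, at points where $\psi>0$. Prolonging them, we get a solution $Z'$ of \eqref{sys} near $\Omega_z$. Since $Z'-Z$ vanishes to infinite order on $\Omega_z$, another cutoff produces a state equal to $Z'$ near $\Omega_z$. This state attains values smaller than $z$.

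Uniqueness follows by the same continuation in $z$, from Lemma \ref{lem:geom} and the uniqueness of classical solutions. It only requires $Z\in C^5$.
\end{proof}

For small $\varepsilon$, the boundary of $\Omega_0$ in $0<t<T_1$ has the following three parts.

The \emph{crease} $\{\psi=\psi_X=0\}$ is a graph $t=T_*(y)$, $X=X_*(y)$, and $|T_*-\bar T|\le C\varepsilon$.

The \emph{front} $\{\psi=0,\ \psi_X>0\}$ is a graph $X=X_+(t,y)$, where $X_+$ is a smooth function of $(\sqrt{t-T_*},y)$. We put
\[
\phi(t,y)=x(t,X_+,y),\qquad u_*(t,y)=U(t,X_+,y).
\]
Since $x_X=0$ on the front, we have $\phi_a=x_a$ there. Hence
\begin{equation}\label{null}
\phi_t=c(u_*)\sqrt{1+|\nabla_y\phi|^2}.
\end{equation}

The \emph{horizon} $\{w=0,\ \psi_X<0\}$ is a characteristic graph $t=t_H(X,y)$, smooth up to the crease. By \eqref{wX}, $t_H-T_*\simeq(X_*-X)^5$. We write its image in physical space as $x=\phi_-(t,y)$.

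We also record that $\gamma\chi=2\ell\psi\le-c_0$ on $\Omega_0\cap Q$. In particular, $\chi$ and $c'(U)$ do not vanish there.

\section{Existence behind the front}\label{sec:behind}

We fix an even integer $S$, large in terms of $d$. Then we fix $M$ much larger than $S$, and $m$ much larger than $M$. All constants in this section are uniform on $\cD$ and are unaffected by decreasing $\varepsilon$.

\subsection{An approximate solution}
Consider the part $X\le X_*(y)$ of $Q$. Let $\psi^0,\chi^0$ equal $\psi,\chi$ below the horizon, and equal their Taylor polynomials of degree $M$ in $t-t_H$ above it. Let $x^0,U^0$ solve $x^0_X=(\psi^0)^2$ and $U^0_X=\psi^0\chi^0$, and agree with $x,U$ on $X=-\delta_0$. Then $Z^0=(x^0,U^0,\psi^0,\chi^0)$ is of class $C^M$ and equals $Z$ below the horizon. Above the horizon it solves \eqref{sys}, and agrees with the state $Z$, up to errors of order $(t-t_H)^{M-2}$. These errors are smaller than every term kept below, and we do not mention them again. In this section we write $\psi,\chi$ for $\psi^0,\chi^0$.

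Near the crease we can factor
\begin{equation}\label{factor}
\psi=q\,\big(\xi^2-(t-T_*)\big),\qquad q\simeq1,
\end{equation}
where $\xi=\xi(X,y)\ge0$ vanishes at $X=X_*$ and $-\xi_X\simeq1$. Let $X_-(t,y)$ be given by $\xi^2=t-T_*$. For a small $\xi_0$, we work in the wedge
\[
t_H\le t\le T_*+\xi^2,\qquad \xi\le\xi_0 .
\]
Let $\zeta$ be a smooth function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$. Define $Y$ by
\[
t-T_*=Y+\zeta(Y/\xi^2)\,(t_H-T_*),
\]
and put
\[
\eta=\sqrt Y,\qquad \sigma=\eta/\xi,\qquad \theta=1-\sigma^2 .
\]
The wedge becomes the set of $(\xi,\sigma,y)\in[0,\xi_0]\times[0,1]\times\T$. The face $\xi=0$ is the crease, the face $\sigma=0$ is the horizon, and the face $\sigma=1$ is $X=X_-$. Moreover $\psi\simeq\xi^2\theta$.

Call a function of $(\xi,\sigma,y)$ \emph{regular} if it is bounded in $C^{M-j}$, where $j$ is an absolute constant which may grow from line to line. Each function estimated in Lemmas \ref{lem:approx} and \ref{lem:coef} is a regular function divided by a monomial in $\xi,\sigma,\theta$. By Taylor's formula, if such a function is $O(\mathsf m)$ for a monomial $\mathsf m$, then it is $\mathsf m$ times a regular function. So pointwise bounds may be differentiated. For the same reason, a regular function which vanishes on a face is divisible by $\xi$, $\sigma$ or $\theta$, respectively.

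We have $Y_a,Y_{ab},Y_{aX}=O(1)$ and $Y_X=O(\xi^4)$, and $Y_X=0$ for $\sigma^2\ge\frac12$. Hence, for a monomial $\mathsf m$ in $\xi$ and $\eta$,
\begin{equation}\label{dX}
\partial_XO(\mathsf m)=O(\mathsf m/\xi)+O(\mathsf m\,\xi^4/Y).
\end{equation}

We now move the face $X=X_-$ onto the front. For $t=T_*+Y$, let
\[
D(Y,y)=\phi(t,y)-x^0(t,X_-,y),\qquad E(Y,y)=u_*(t,y)-U^0(t,X_-,y).
\]
These are $C^{M-j}$ functions of $(\eta,y)$. They are the integrals from $X_-$ to $X_+$ of the quantities $\psi^2$ and $\psi\chi$ of the state $Z$. This interval has length $O(\eta)$, and $\psi=O(\eta^2)$ on it. Thus $D=O(\eta^5)$ and $E=O(\eta^3)$. Put
\[
\tilde x=x^0+D(Y,y),\qquad \tilde U=U^0+E(Y,y).
\]
From now on $\mu,\rho,\ell,n,\gamma,e,\Gamma$ are formed with $(\tilde x,\tilde U)$. We have
\begin{equation}\label{compare}
\begin{gathered}
\tilde U-U^0,\ \tilde x_a-x^0_a=O(\eta^3),\qquad \tilde U_a-U^0_a,\ \tilde x_{ab}-x^0_{ab}=O(\eta),\\
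\mu-\psi^2=O(\eta^3\xi^4),\qquad \tilde U_X-\psi\chi=O(\eta\xi^4),\qquad \rho-\chi/\psi=O(\eta).
\end{gathered}
\end{equation}
The three differences in the second line vanish for $\sigma^2\ge\frac12$. In particular $\mu\simeq\xi^4\theta^2$. The map $(t,X,y)\mapsto(t,\tilde x,y)$ is therefore injective. It sends $\sigma=0$ to $x=\phi_-$ and $\sigma=1$ to $x=\phi$. We define $\tilde u$ by $\tilde u(t,\tilde x,y)=\tilde U$. It has the correct values on both faces.

\begin{lemma}\label{lem:approx}
We have $n=O(\eta^3\xi\theta^2)$, $\Gamma(Y,Y)=O(Y\xi^2)$ and $\mu\cN[\tilde u]=O(\eta\theta)$.
\end{lemma}

\begin{proof}
Expanding about $Z^0$ gives $n=2\gamma E-2(\ell Y)D_Y+O(\eta^5)$. So $n/\eta^3$ is regular, and on $\xi=0$ it does not depend on $\sigma$. On $\sigma=1$ we have $n=0$ by \eqref{null}, and $n_X=2\psi e=0$. Hence $n/\eta^3$ vanishes to second order on $\sigma=1$, and it vanishes on $\xi=0$. This is the first bound. It implies $n/\mu=O(1)$.

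By \eqref{Gamma}, $\Gamma(Y,Y)=O(\xi^4)$. Near $\sigma=0$ we have $Y=t-t_H$, and the horizon is characteristic for $Z^0$. Together with \eqref{compare}, this shows that $\Gamma(Y,Y)$ vanishes to second order in $\sigma$. The second bound follows.

For the third we use \eqref{star}. By \eqref{dX}, the last term there is $O(\eta^3/\xi^2)+O(\eta\xi^3)$, which is $O(\eta)$. The sum of the other terms vanishes for $Z^0$. When we pass to $(\tilde x,\tilde U)$, the derivative $E_{YY}=O(1/\eta)$ appears with the coefficient
\[
\mu g^{ab}Y_aY_b-2(\ell Y)Y_X=\Gamma(Y,Y)+(n/\mu)Y_X^2=O(Y).
\]
All other changes are $O(\eta)$, by \eqref{compare} and because $E_Y$ and $\nabla_yE_Y$ are $O(\eta)$. Thus $\mu\cN[\tilde u]=O(\eta)$.

Near $\sigma=1$ formula \eqref{star2} applies. As $\psi\to0$ we have $n/\psi^2\to e/\psi_X$, and so $\partial_X(n\chi/\psi)\to2\chi e-\chi e=\chi e$. Hence $\mu\cN[\tilde u]$ vanishes on $\sigma=1$.
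\end{proof}

\subsection{The equation for the correction}
We first adapt the transversal coordinates to the rays of the two faces. The rays of the front are the integral curves of $\ell$. They satisfy $dy/d\eta=O(\eta)$, with a regular right-hand side. So there is $A(Y,y)=O(Y)$ such that $y+A$ is constant along them. The rays of the horizon are the integral curves of $\Gamma(Y,\cdot)$, and they satisfy $dy/d\xi=O(\xi^4)$. So there is $A_H(\xi,y)=O(\xi^5)$ such that $y+A_H$ is constant along them. We define coordinates $(\tau,r,\hat y)$, with $r\ge0$, by
\[
Y=e^{\tau-r},\qquad \xi^2=e^{\tau+r},\qquad \hat y=y+A(Y,y)+\zeta(\sigma^2)A_H(\xi,y).
\]
Then $\sigma=e^{-r}$, $e^\tau=\xi\eta$ and $\sinh r=\theta/(2\sigma)$. The front is $r=0$. Regular functions have bounded derivatives in $(\tau,r,\hat y)$.

Let $J$ be the Jacobian of $(t,X,y)$ with respect to $(\tau,r,\hat y)$, taken positive. Then $J=Y\xi|\xi_X|^{-1}(1+O(\xi))$. With $\sC=c^2$, and with $\nabla,\Delta$ taken in physical space, put
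\begin{gather*}
G(f,h)=J\,\Gamma(f,h),\qquad H(f,h)=J\mu\,\nabla f\cdot\nabla h,\qquad \cV=-\sC'(\tilde u)J\mu\,\Delta\tilde u,\\
\omega=Y\xi\theta^2,\qquad B=\xi^{7/2}\sigma\theta .
\end{gather*}
Note that $J\mu\simeq B^2$. We write $G^{ij},H^{ij}$ for components in the new coordinates. Let $\beta(\hat y)>0$ be the value of $\ell(t-T_*)$ on the crease.

\begin{lemma}\label{lem:coef}
There is a uniformly positive definite matrix $a_0(\hat y)$ such that, for $i,j\in\{\tau,r\}$,
\begin{gather}
\begin{gathered}
G^{\tau\tau}=\beta+O(\xi),\qquad G^{rr}=-\beta+O(\xi),\qquad G^{\tau r}=O(\xi),\\
G^{i\hat y}=O(\xi\theta B),\qquad G^{\hat y\hat y}=-B^2(\beta a_0+O(\xi)),
\end{gathered}\label{G}\\
\cV=-\frac{2G^{rr}}{\sinh^2r}+O(\xi/\theta),\label{V}\\
\begin{gathered}
\omega H^{ij}=O(1),\qquad \omega H^{i\hat y}=O(\theta B),\qquad H^{\hat y\hat y}=O(B^2),\\
H(\tau,\tilde u),\ H(r,\tilde u)=O(1/\theta),\qquad H(\hat y,\tilde u)=O(B),\qquad H(\tilde u,\tilde u)=O(\xi).
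\end{gathered}\label{H}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We prove \eqref{G}. We have $d\tau=d\xi/\xi+dY/(2Y)$ and $dr=d\xi/\xi-dY/(2Y)$. By \eqref{Gamma} and Lemma \ref{lem:approx},
\[
\Gamma(Y,\xi)=|\xi_X|(\beta+O(\xi)),\qquad \Gamma(\xi,\xi)=O(1),\qquad \Gamma(Y,Y)=O(Y\xi^2).
\]
This gives the first line.

Next, $\hat y_a=O(1)$ and $\hat y_X=O(\xi^4)$, and $\hat y_X=0$ near $\sigma=1$. The function $\ell\hat y$ vanishes on $\sigma=1$ by the choice of $A$. It does so to second order, because $\partial_X\ell^a=0$ there. For $Z^0$ we have $\partial_X\ell^a=O(\psi)$. Hence the values of $\ell^a$ at a point of the wedge and at the point of the front with the same $(Y,y)$ differ by $O(\xi^3)$. The same is true of $\hat y_a$. Therefore $\ell\hat y=O(\xi^3\theta^2)$, and so $\Gamma(\xi,\hat y)=O(\xi^3\theta^2)$.

We also have $\Gamma(Y,\hat y)=O(\xi^4\theta^2)$. This function vanishes on $\sigma=0$ by the choice of $A_H$, so it is $O(\eta\xi^3\theta^2)$. It follows that $G^{i\hat y}=O(\eta\xi^4\theta^2)$, which is $O(\xi\theta B)$.

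Finally $\Gamma(\hat y,\hat y)=\mu(g^{ab}\hat y_a\otimes\hat y_b+O(\xi))$. On the crease the covectors $\hat y_a$ are $g$-orthogonal to $x_a$, and $g^{ab}x_ax_b=c^2>0$. So the matrix $g^{ab}\hat y_a\otimes\hat y_b$ is negative definite there.

\textbf{Step 2.} We prove \eqref{V}. By \eqref{piola},
\[
\mu\Delta\tilde u=\partial_X\big((1+|\nabla_y\tilde x|^2)\rho-\nabla_y\tilde x\cdot\nabla_y\tilde U\big)+\dv_y\big(\mu\nabla_y\tilde U-\tilde U_X\nabla_y\tilde x\big).
\]
By \eqref{dX} and \eqref{compare}, this equals $-(1+|\nabla_y\tilde x|^2)\chi\psi_X/\psi^2$ up to terms bounded by $C(1/\psi+\xi^4/\eta)$. Hence $\cV=\cV_0+O(\xi/\theta)$, where $\cV_0=2J\gamma\chi\psi_X/\psi^2$.

The function $\theta^2(\cV_0+2G^{rr}/\sinh^2r)$ is regular. It is enough to show that it vanishes on $\xi=0$ and on $\sigma=1$. As $\xi\to0$, \eqref{factor} gives to leading order
\[
\psi=q\xi^2\theta,\qquad \psi_X=2q\xi\xi_X,\qquad \gamma\chi=2\ell\psi=-2q\beta .
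\]
So $\cV_0\to8\beta\sigma^2/\theta^2=2\beta/\sinh^2r$, as required. On $\sigma=1$ we have $n/\mu=e/\psi_X$, and therefore
\[
\Gamma(\psi,\psi)=-(2\ell\psi+e)\psi_X=-\gamma\chi\psi_X .
\]
Both $r$ and $\psi$ vanish simply on this face. Thus $G^{rr}/r^2$ and $J\Gamma(\psi,\psi)/\psi^2$ have the same leading term, which is that of $-\cV_0/2$.

\textbf{Step 3.} The physical gradients satisfy
\begin{equation}\label{grad}
|\nabla\tau|+|\nabla r|\le C\Big(\frac1Y+\frac1{\xi\mu}\Big),\qquad |\nabla\hat y|\le C,\qquad |\nabla\tilde u|\le\frac C\psi,
\end{equation}
and so do the physical time derivatives. Multiplying by $J\mu\simeq Y\xi^5\theta^2$ gives \eqref{H}.
\end{proof}

We look for a solution of the form
\[
u=\tilde u+v,\qquad v=\omega k .
\]
Write $\bD=(\partial_\tau,\partial_r,B\nabla_{\hat y})$. Consider a function of $(\tau,r,\hat y)$ and of $(k,\bD k)$, the latter ranging over a fixed neighborhood of zero. We call it \emph{small} if its derivatives up to order $S+1$ are bounded, and if its restriction to $k=\bD k=0$ is $O(\xi)$ together with its derivatives up to that order. A \emph{remainder} is an expression
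\[
\frac\omega\theta\,b_0k+\omega\,b_1\cdot(k,\bD k),
\]
where $b_0,b_1$ are small and $b_0$ does not depend on $\bD k$.

\begin{lemma}\label{lem:eq}
For small $k,\bD k$, the equation $\cN[\tilde u+v]=0$ is equivalent to
\begin{equation}\label{eq}
\cP v=F,\qquad F=\frac\omega\theta(f+b_0k)+\omega\,b_1\cdot(k,\bD k),
\end{equation}
where $f=O(\eta)$ does not depend on $k$, the functions $b_0,b_1$ are as above, and
\begin{multline*}
\cP v=v_{\tau\tau}-v_{rr}+\frac{2v}{\sinh^2r}-B^2a_0:\nabla^2_{\hat y}v\\
+a_1v_{\tau\tau}+a_2v_{\tau r}+\theta B\,(a_3\cdot\nabla_{\hat y}v_\tau+a_4\cdot\nabla_{\hat y}v_r)+B^2a_5:\nabla^2_{\hat y}v .
\end{multline*}
The coefficients $a_1,\dots,a_5$ are small and do not depend on $\bD k$.
\end{lemma}

\begin{proof}
Now $i,j$ run over all the new coordinates. Put $[\sC]=\sC(u)-\sC(\tilde u)$ and $[\sC']=\sC'(u)-\sC'(\tilde u)$. We have
\[
J\mu\,\cN[u]=\partial_i\big((G^{ij}-[\sC]H^{ij})u_j\big)+\tfrac12\sC'(u)H(u,u).
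\]
Using $\partial_i[\sC]=\sC'(u)v_i+[\sC']\tilde u_i$, we find
\begin{multline}\label{expand}
J\mu\,\cN[u]=J\mu\,\cN[\tilde u]+\partial_i(G^{ij}v_j)-[\sC]J\mu\,\Delta\tilde u-[\sC']\big(\tfrac12H(\tilde u,\tilde u)+H(\tilde u,v)\big)\\
-[\sC]\,\partial_i(H^{ij}v_j)-\tfrac12\sC'(u)H(v,v).
\end{multline}
By Lemma \ref{lem:approx}, the first term is $\omega\theta^{-1}O(\eta)$. Let $\equiv$ denote equality up to a remainder. Since $\bD v=\omega(\bD k+O(1/\theta)k)$ and $\omega/\theta^2=Y\xi$, Lemma \ref{lem:coef} gives
\[
\partial_i(G^{ij}v_j)\equiv G^{ij}v_{ij},\qquad -[\sC]J\mu\,\Delta\tilde u\equiv\cV v\equiv-\frac{2G^{rr}}{\sinh^2r}\,v .
\]
It also shows that the term containing $[\sC']$ is a remainder.

The last two terms of \eqref{expand} contain singular parts which cancel. Let $\varpi=2\theta_r/\theta$ and $v^\sharp_j=v_j-\varpi v\,\delta_j^r$. Then $v^\sharp_j=\theta^2\partial_j(Y\xi k)$ contains no factor $1/\theta$, and so $H^{ij}v^\sharp_iv^\sharp_j\equiv0$ by \eqref{H}. Moreover
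\[
\partial_iH^{ij}=-\varpi H^{rj}+\theta^{-2}\partial_i(\theta^2H^{ij}),
\]
and by \eqref{H} the second term contributes a remainder. Since $[\sC]=\sC'(u)v+O(v^2)$, we get
\begin{align*}
-[\sC](\partial_iH^{ij})v_j-\tfrac12\sC'(u)H(v,v)&\equiv\sC'(u)\big(\varpi vH^{rj}v_j-\tfrac12H^{ij}v_iv_j\big)\\
&=\tfrac12\sC'(u)\big(\varpi^2v^2H^{rr}-H^{ij}v^\sharp_iv^\sharp_j\big)\equiv\frac{2[\sC]H^{rr}}{\sinh^2r}\,v .
\end{align*}
The last step uses $\frac12\varpi^2=2/\sinh^2r+O(1/\theta)$. With $\hat G=G-[\sC]H$, we have shown that
\[
J\mu\,\cN[u]\equiv\frac\omega\theta\,O(\eta)+\hat G^{ij}v_{ij}-\frac{2\hat G^{rr}}{\sinh^2r}\,v .
\]
It remains to divide by $-\hat G^{rr}$, which is $\beta$ plus a small function.
\end{proof}

\subsection{Existence and uniqueness of the correction}
In this subsection $\partial^\alpha$ denotes derivatives in $(\tau,\hat y)$ only, and $H^s$ is the Sobolev space in these variables.

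\begin{theorem}\label{th:behind}
For every sufficiently small $\delta>0$, the NVW equation has a $C^2$ solution $u=\tilde u+\omega k$ in the part $\xi<\delta$ of the open wedge, with
\begin{equation}\label{class}
|\partial^\alpha k|+|\partial^\alpha k_r|\le(\xi\eta)^{1/3},\qquad|\alpha|\le2 .
\end{equation}
Suppose that $\xi<\delta$ on the part $t\le T$ of the wedge. Then $u$ is the only solution on that part which satisfies \eqref{class}.
\end{theorem}

\begin{proof}
We extend \eqref{eq} to all $\tau\in\R$ and $r>0$. We multiply $a_1,\dots,a_5$ and $F$ by a smooth function of $\xi/\delta$ which is $1$ for $\xi\le\delta$ and $0$ for $\xi\ge2\delta$. In the definition of $B$ we replace $\xi$ by $\delta\,\Xi(\xi/\delta)$, where $\Xi$ is smooth and concave, equals the identity on $[0,2]$, and is constant on $[3,\infty)$. Then
\[
B\le C\delta^{7/2},\qquad |\partial^\alpha B|\le CB,\qquad 0\le B_\tau\le\tfrac74B .
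\]

Let $p=\frac{11}6$ and $\varphi=p\tau-r/2$. To a function $v=\omega k$ we associate $h=e^{-\tau/3}k$, so that $v=e^\varphi\theta^2h$. Put
\begin{gather*}
\|v\|_s^2=\sum_{|\alpha|\le s}\int e^{-2\varphi}\big(|\bD\partial^\alpha v|^2+\theta^{-2}|\partial^\alpha v|^2\big)\,d\tau\,dr\,d\hat y,\\
m_s(r)=\|h(r)\|_{H^s}+\theta\|\bD h(r)\|_{H^s},\\
\tn v=\|v\|_S+\sup_{r>0}\big(\theta^{1/2}m_{S-2}(r)+m_{S-4}(r)+\|h_r(r)\|_{H^{S-5}}\big).
\end{gather*}
Then $\|v\|_s^2\simeq\int\theta^2m_s^2\,dr$. We take $S$ so large that $H^{S-5}\subset C^{S/2+2}$.

Let $\tn{v'}\le1$, and let $k',h',m'_s$ correspond to $v'$. We evaluate the coefficients of $\cP$, and the function $F$, at $k'$, and we solve the linear equation $\cP v=F$. For $\xi\le2\delta$ we have $e^{\tau/3}\le C\delta^{2/3}$. So $a_1,\dots,a_5$ and their first derivatives are bounded by $C\delta^{2/3}$. Also $f=O(e^{(\tau-r)/2})$. The Moser inequalities therefore give, for $s\le S$ and each $r$,
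\begin{equation}\label{Fest}
\|e^{-\varphi}F(r)\|_{H^s}\le C\theta\big(\delta^{1/3}e^{-2r/3}+\delta^{2/3}m'_s(r)\big).
\end{equation}

\textbf{Step 1.} We prove that if $\|v\|_1<\infty$, then
\begin{equation}\label{coer}
\int e^{-2\varphi}(\cP v)\,v_\tau\ge C^{-1}\|v\|_0^2 .
\end{equation}
Here the term with $v_{rr}$ is understood after one integration by parts. The functions $v$ and $v_\tau$ vanish at $r=0$, so no boundary terms arise. The first line of $\cP$ contributes
\[
\int e^{-2\varphi}\Big(pv_\tau^2+pv_r^2+v_\tau v_r+\frac{2pv^2}{\sinh^2r}+\Big(p-\frac{B_\tau}B\Big)B^2a_0\nabla_{\hat y}v\cdot\nabla_{\hat y}v\Big)+O(\delta)\|v\|_0^2 .
\]
We have $p>\frac74$ and $p\|e^{-\varphi}v\|_{L^2}\le\|e^{-\varphi}v_\tau\|_{L^2}$. Hence the integral is comparable to $\|v\|_0^2$. In the second line of $\cP$ we use
\[
2v_{ij}v_\tau=\partial_i(v_jv_\tau)+\partial_j(v_iv_\tau)-\partial_\tau(v_iv_j)
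\]
and $|\partial_r(\theta B)|\le CB$. That line contributes $O(\delta^{2/3})\|v\|_0^2$, and \eqref{coer} follows.

\textbf{Step 2.} We solve a truncated problem. Let $\Pi_\nu$ be the Fourier projection in $(\tau,\hat y)$ onto frequencies of size at most $\nu$. Consider the Hilbert space of all $v$ with $\|v\|_0<\infty$ and $\Pi_\nu h=h$. The operators $\partial^\alpha$ are bounded on it, and $\partial_\tau$ is invertible because $p\ne0$. By \eqref{coer} and the Lax--Milgram lemma, it contains a solution of
\[
\Pi_\nu\big(e^{-\varphi}(\cP v-F)\big)=0 .
\]
We shall bound $\tn v$ independently of $\nu$.

The operator $-\partial_r^2+2/\sinh^2r$ commutes with $\partial^\alpha$. Each remaining term of $\cP v$ is a coefficient times a derivative in $(\tau,\hat y)$ of a component of $\bD v$. In each product we estimate in $L^\infty$ the factor with fewer derivatives. This gives
\[
\|e^{-\varphi}[\partial^\alpha,\cP]v(r)\|_{L^2}\le C\delta^{2/3}\theta\big(m_S(r)+m'_S(r)\tn v\big),\qquad|\alpha|\le S .
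\]
We apply \eqref{coer} to $\partial^\alpha v$ and use \eqref{Fest}. The result is
\begin{equation}\label{top}
\|v\|_S\le C\mathcal A,\qquad \mathcal A=\delta^{1/3}(1+\tn v).
\end{equation}

\textbf{Step 3.} We bound the rest of $\tn v$ by reading the equation as an ordinary differential equation in $r$. Since $(\theta^2)_{rr}-2\theta^2/\sinh^2r=O(\theta)$, we have
\[
e^{-\varphi}\Big(v_{rr}-\frac{2v}{\sinh^2r}\Big)=\theta^{-2}(\theta^4h_r)_r-\theta^2h_r+O(\theta)h .
\]
Hence, for $1\le s\le S$,
\begin{equation}\label{ode}
\|(\theta^4h_r)_r\|_{H^{s-1}}\le C\theta^3\big(m_s+\mathcal A\,m'_s+\mathcal A\,e^{-2r/3}\big).
\end{equation}
For $s=S$ the right-hand side is integrable at $r=0$. So $\theta^4h_r$ has a limit there, and the limit is zero because $\theta^2h_r$ is square integrable. For $r\le1$ we integrate \eqref{ode} from $0$ to bound $h_r$, and then we integrate $h_r$ from $1$ to bound $h$. We do this for $s=S$, using \eqref{top} and the Cauchy--Schwarz inequality, and then for $s=S-2$ and $s=S-4$. We obtain in turn
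\begin{align*}
\|h_r\|_{H^{S-1}}&\le C\mathcal A\,\theta^{-3/2},& m_{S-2}&\le C\mathcal A\,\theta^{-1/2},\\
\|h_r\|_{H^{S-3}}&\le C\mathcal A\,\theta^{-1/2},& m_{S-4}&\le C\mathcal A,\\
\|h_r\|_{H^{S-5}}&\le C\mathcal A .
\end{align*}
For $r\ge1$ these bounds follow from \eqref{top}, \eqref{ode} with $s=S$, and the Sobolev inequality on unit intervals.

For $s=1$ no coefficient is differentiated, so \eqref{ode} holds with $\mathcal A$ replaced by $1$. All $H^s$ norms are equivalent on the range of $\Pi_\nu$. The same three integrations therefore show beforehand that $\tn v$ is finite. Thus $\tn v\le C\mathcal A$, and for small $\delta$,
\begin{equation}\label{ball}
\tn v\le C\delta^{1/3}\le1 .
\end{equation}
A weak limit as $\nu\to\infty$ solves $\cP v=F$ and satisfies \eqref{ball}. It is unique by \eqref{coer}.

\textbf{Step 4.} We have defined a map $v'\mapsto v$ of the ball $\tn v\le1$ into itself. This ball is complete for the norm $\|\cdot\|_0$. Let $v_1,v_2$ be the images of $v_1',v_2'$, and let $\cP_1$ be the operator belonging to $v'_1$. The derivatives of $v_2$ which are multiplied by $a_1,\dots,a_5$, taken with their factors of $B$, are bounded by $Ce^{\tau/3}\omega/\theta$. Therefore
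\begin{equation}\label{contr}
|\cP_1(v_1-v_2)|\le C\delta^{2/3}\big(|\bD(v_1'-v_2')|+|v_1'-v_2'|/\theta\big).
\end{equation}
By \eqref{coer}, the map is a contraction in $\|\cdot\|_0$. Its fixed point satisfies \eqref{class} by \eqref{ball}. It is of class $C^2$ for $r>0$, since the equation expresses $v_{rr}$ by continuous functions.

\textbf{Step 5.} Let $v_1,v_2$ be two solutions for $t\le T$ which satisfy \eqref{class}. Then \eqref{contr} holds with $v_i'=v_i$. We repeat Step 1 for $v_1-v_2$ on the region $t\le T$, now with $p=\frac95$. This is still larger than $\frac74$. By \eqref{class}, the integrands are bounded by $Ce^{\tau/15}$, which is integrable on $\tau+r\le0$.

The only new term is the flux through $t=T$. The principal part of $\cP_1$ is conformal to that of the wave equation, and it is negative definite on the span of $dr$ and $d\hat y$. So $\partial_\tau$ is timelike. It is future directed, since on the front it points along the rays. The potential is positive. Hence the flux is nonnegative, and $v_1=v_2$.
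\end{proof}

\section{Back to the original variables}

A \emph{weak solution} of \eqref{nvw} is a continuous function $u$ with $(u_t,\nabla u)\in C([0,T];L^2)$ which takes the initial data and satisfies
\[
u_{tt}-\dv(c^2\nabla u)+cc'|\nabla u|^2=0
\]
in the sense of distributions. We can now state and prove the main result.

\begin{theorem}\label{th:main}
Let $d\ge2$ and $L>0$, and let $(\bar u_0,\bar u_1)$ generate a nondegenerate plane wave with breaking time $\bar T$. There are $N_0$, $\varepsilon>0$ and $T>\bar T$ such that, for all $(u_0,u_1)\in\cD(N_0,\varepsilon)$, problem \eqref{nvw} has a weak solution $u$ on $[0,T]$ with the following properties.
\begin{enumerate}
\item[(i)] There are a smooth function $T_*\colon\T\to(0,T)$ and a wedge
\[
\cW=\{T_*(y)\le t\le T,\ \phi_-(t,y)\le x\le\phi(t,y)\},
\]
whose two faces are characteristic and meet at $t=T_*(y)$. The solution is $C^\infty$ outside $\cW$ and $C^2$ in its interior. For $t>T_*(y)$ it is $C^1$ across $x=\phi_-$.
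\item[(ii)] For $t>T_*(y)$, as $x\to\phi\pm0$,
\[
u=u_*(t,y)+p_\pm(t,y)|x-\phi|^{2/3}+O(|x-\phi|),\qquad \mp c'(u_*)p_\pm\simeq(t-T_*)^{-1/6}.
\]
The classical solution breaks at time $\min T_*$.
\item[(iii)] The function $c'(u)u_x$ is bounded above, and in the sense of distributions
\[
\partial_t\tfrac12\big(u_t^2+c^2|\nabla u|^2\big)-\dv(c^2u_t\nabla u)=-\mathsf d(t,y)\,\delta(x-\phi).
\]
Here $\mathsf d=0$ for $t\le T_*$, and otherwise
\[
\mathsf d=\tfrac49\,\phi_t\,|cc'(u_*)|\,(1+|\nabla_y\phi|^2)\big(|p_+|^3+|p_-|^3\big).
\]
In particular $\cE(0)-\cE(t)\simeq\int(t-T_*(y))_+^{1/2}\,dy$.
\item[(iv)] Any solution with the same data which is $C^2$ off the faces of $\cW$, and has the form $\tilde u+\omega k$ with \eqref{class} in $\cW$, is equal to $u$.
\item[(v)] The map $(u_0,u_1)\mapsto(u_t,\nabla u)$ is continuous from $\cD$, with the $H^{N_0}$ distance, to $C([0,T];L^2)$.
\end{enumerate}
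\end{theorem}

\begin{proof}
\textbf{Step 1.} We assemble the solution. Fix a small $\delta$ as in Theorem \ref{th:behind}. On the wedge we have $\xi^5\le C(t-T_*)$. Choose $T\in(\bar T,T_1)$ with $T-\bar T$ a small multiple of $\delta^5$. Then decrease $\varepsilon$ so that $|T_*-\bar T|<T-\bar T$. The part $t\le T$ of the wedge now lies in $\xi<\delta$, and its image is $\cW$. By the proof of Lemma \ref{lem:geom}(iii), the image of $\Omega_0$ covers the rest of the slab $0\le t\le T$ exactly once.

We define $u$ by Theorem \ref{th:ahead} outside $\cW$ and by Theorem \ref{th:behind} in $\cW$. It is continuous. At points of the horizon off the crease, the first derivatives in $(t,X,y)$ of $D$, $E$ and $v$ are $O(\eta^3)$, $O(\eta)$ and $O(\eta^{1/3})$. So $u$ is $C^1$ there, and (i) holds. Statement (iv) follows from classical uniqueness outside $\cW$ and from Theorem \ref{th:behind} inside.

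Let $\partial u=(u_t,\nabla u)$. By \eqref{grad} and \eqref{class}, the physical derivatives of $v$ are bounded by $C\delta^{2/3}/\psi$. Hence $|\partial u|\le C/\psi$ and $\mu\simeq\psi^2$ in both regions. Also, $u_x$ has the sign of $\chi$ in $\cW$ and on the image of $\Omega_0\cap Q$. So $c'(u)u_x<0$ there, while $u_x$ is bounded elsewhere. Since $\psi_{XX}\ge c_0$ where $\psi$ is small,
\begin{equation}\label{Lp}
\sup_{t,y}\int|\partial u|^{9/4}\,dx\le C\sup_{t,y}\int_{|X|\le C}\psi^{-1/4}\,dX\le C,
\end{equation}
uniformly on $\cD$. The last integral is taken over both regions.

\textbf{Step 2.} We describe $u$ near the front. On each side, $x-\phi$ is the integral of $\psi^2$ from $X_\pm$. Likewise $u-u_*$ is the integral of $\psi\chi$, with the term $\omega k$ added behind the front. At $X_\pm$ we have $\pm\psi_X\simeq(t-T_*)^{1/2}$, and the term $\omega k$ has relative size $O(\delta^{2/3})$. With $z=x-\phi$, it follows that
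\[
u=u_*+|z|^{2/3}\,\mathsf p_\pm(t,|z|^{1/3},y)\qquad\text{for small }\pm z>0,
\]
where $\mathsf p_\pm$ are Lipschitz, locally in $t>T_*$. Their boundary values $p_\pm$ have the sign of $\pm\chi$ and are comparable in size to $|\psi_X|^{-1/3}$. Since $c'\chi<0$, and $u_x=\chi/\psi$ blows up at the crease, this proves (ii).

\textbf{Step 3.} We verify the equation and the energy balance. Both hold classically off the two faces. Both hold across the horizon, where $u$ is $C^1$.

Near the front we use the formulas of Section \ref{sec:sys} with $z$ in place of $X$. Then $\mu=1$ and $x_a=\phi_a$. Let $\gamma_*=cc'(u_*)(1+|\nabla_y\phi|^2)$. By \eqref{null} and Step 2,
\begin{gather*}
n=2\gamma_*p_\pm|z|^{2/3}+O(|z|),\qquad u_z=\pm\tfrac23p_\pm|z|^{-1/3}+O(1),\\
u_a=\partial_au_*+O(|z|^{2/3}),
\end{gather*}
where $u_a$ is now taken at fixed $z$. By \eqref{flux}, the flux of $(u_t,-c^2\nabla u)$ through a level set of $z$ is $-\ell u-nu_z$. It has the same limit from both sides. So the equation holds across the front.

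The flux of energy through a level set of $z$ is
\[
\tfrac12\phi_t\,nu_z^2-nu_tu_z-u_t\,\ell u+\tfrac12\phi_t\,g^{ab}u_au_b ,
\]
again with $u_t$ at fixed $z$. The first term tends to $\frac49\phi_t\gamma_*p_\pm^3$, and the others have equal limits on the two sides. The jump is $\frac49\phi_t\gamma_*(p_+^3-p_-^3)=-\mathsf d$. By (ii), $\mathsf d\simeq(t-T_*)^{-1/2}$.

It remains to treat the crease. Remove its $s$-neighborhood by a cutoff with gradient $O(1/s)$. For each $y$, this neighborhood has size $O(s)$ in $t$ and in $x$. By \eqref{Lp} and H\"older's inequality, the integral of $1+|\partial u|^2$ over it is $O(s^{1+1/9})$. The errors in both identities therefore tend to zero with $s$.

\textbf{Step 4.} We prove continuity. Let a sequence of data converge in $\cD$, with solutions $u_j$, and let $u$ be the solution for the limit. Along a subsequence the states converge in $C^{m-1}$. By the uniqueness in Theorem \ref{th:ahead}, the limit agrees on $\Omega_0$ with the state belonging to $u$.

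The objects of Section \ref{sec:behind} were built from the values of $Z$ on $\Omega_0$ by fixed formulas. So the coordinates, the function $\tilde u$ and the coefficients of \eqref{eq} converge. By \eqref{ball}, the corrections converge locally in $C^1$ along a further subsequence. The limit lies in the ball $\tn v\le1$ and solves the limiting equation, so it is the fixed point belonging to $u$. Hence $\partial u_j\to\partial u$ locally uniformly off the faces of $\cW$.

If $t_j\to t$, it follows that $\partial u_j(t_j)\to\partial u(t)$ almost everywhere. The supports are uniformly bounded, so \eqref{Lp} gives convergence in $L^2$. For a constant sequence of data, this shows that $\partial u\in C([0,T];L^2)$. In general it gives (v). Integrating the energy balance completes the proof of (iii).
\end{proof}

\section{Examples}\label{sec:ex}

We relate Definition \ref{def:plane} to the one-dimensional theory, and we show that it can be met for every nonconstant $c$. In this section $(t,x,U,J,K)(X,Y)$ denotes a smooth solution of the semilinear system of \cite[Section 2]{HR}, in the notation of that paper. It satisfies
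\begin{gather*}
x_X=ct_X,\qquad x_Y=-ct_Y,\qquad 2J_Xx_X=(cU_X)^2,\qquad x_X+J_X>0,\\
U_{XY}=\frac{c'}{2c^3}(x_YJ_X+J_Yx_X)-\frac{c'}{2c}U_XU_Y .
\end{gather*}
Where $x_Y>0$ we may use $(t,X)$ as coordinates. The $X$-derivative of $x$ at fixed $t$ is $2x_X$. Near one of its zeros, it is the square of the smooth function $\psi=\pm cU_X/\sqrt{J_X}$. The $X$-derivative of $U$ at fixed $t$ is $U_X-U_Yt_X/t_Y$, which is a smooth multiple of $\psi$. After the reflection $(x,X)\mapsto(-x,-X)$ we obtain a solution of \eqref{sys} off the set $\psi=0$. By continuity it is a solution everywhere, if that set has no interior.

Thus the smoothness required in Definition \ref{def:plane} is automatic. The definition asks that the first singularity be a single point, that only one family break there, and that $c'\ne0$ and $\psi_{XX}\ne0$ at this point. These are the points of Type 2 in \cite{BHY}. When the critical points of $c$ are nondegenerate, they are the points at which the singular curves of a generic solution are born \cite{BC1}.

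Now let $c'(u^\circ)\ne0$, and let $\pm$ be its sign. Solve the semilinear system near the origin, where $t=x=0$, with the characteristic data
\begin{align*}
&J_X=1,\quad cU_X=\pm X^2,\quad x_X=\tfrac12X^4&&\text{on }Y=0,\\
&U=u^\circ,\quad x_Y=1,\quad J_Y=0&&\text{on }X=0 .
\end{align*}
At the origin $U_{XY}=c'/(2c^3)$ and $t_Y=-1/c$. Hence $\psi=\psi_X=0$, $\psi_{XX}=2$ and $\psi_t<0$ there. Take the Cauchy data of this local solution at a time $-t_0<0$, and cut them off at a fixed small distance from the breaking point. Away from that point they are bounded in every $C^j$, uniformly in $t_0$. For small $t_0$, finite speed of propagation shows that no other singularity appears before time $t_0$. After a shift of time and a relabeling of $X$, these data generate a nondegenerate plane wave, and Theorem \ref{th:main} applies to them in every dimension.

\end{document}
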